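\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

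\title{Whitehead torsion and Cremona groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the Whitehead torsion of a Cremona transformation and use it to show that, over any finite field, the Cremona groups of rank at least $3$ surject onto $\Z$. They are therefore not generated by involutions, which settles Dolgachev's question over finite fields in every dimension. A single cubic transformation of $\bP^3$ provides all the counterexamples. It is not a product of elements of finite order, however many variables one adds. In dimension $3$, it also lies outside the subgroup generated by the transformations that preserve a conic bundle or a fibration in rational surfaces.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{Cremona group} $\Cr_n(k)$ of a field $k$ is the group of birational transformations of $\bP^n_k$. A basic problem is to decide whether it is generated by transformations of a simple kind. It follows from the Noether--Castelnuovo theorem that $\Cr_2(\bC)$ is generated by involutions, and Dolgachev asked whether Cremona groups of higher rank are too (see \cite{Deserti} and \cite[\S 8]{BLZ}).

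The question makes sense over any field. In dimension $2$, Lamy and Schneider \cite{LamySchneider} proved that $\Cr_2(k)$ is generated by involutions whenever $k$ is perfect. In higher dimension, Lin and Shinder \cite[Theorem 1.2]{LS1} gave a negative answer by constructing non-zero homomorphisms $\Cr_n(k)\to\Z$ in three situations: $n=3$ and $k$ is a number field or a suitable function field; $n\geq 4$ and $k\subset\bC$; $n\geq 5$ and $k$ is infinite. They later treated all fields of characteristic $0$ when $n\geq 4$ \cite{LS2}. Using the Sarkisov program, Blanc, Schneider and Yasinsky \cite[Theorem~A]{BSY} showed that $\Cr_n(\bC)$ even has non-abelian free quotients if $n\geq 4$.

These results leave out finite fields, in every dimension $n\geq 3$. In dimension $3$, the examples of \cite{LS1} come from genus $1$ curves without rational points, and there are no such curves over a finite field. The purpose of this paper is to answer the question over finite fields, by means of a different invariant.

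\begin{thm}[Theorem \ref{thcubic} and Corollary \ref{corZ}]
\label{main}
Let $k$ be a field that has a cyclic extension of degree $5$, for instance a finite field. There exist a transformation $f\in\Cr_3(k)$ given by cubic forms and, for every $n\geq 3$, a homomorphism
$$w_n:\Cr_n(k)\to\Z$$
such that $w_n(f\times\Id_{\bA^{n-3}})=1$. In particular, $\Cr_n(k)$ is not generated by elements of finite order if $n\geq 3$.
\end{thm}

Together with the theorem of Lamy and Schneider, this gives a complete answer.

\begin{cor}
Let $k$ be a finite field and let $n\geq 2$. The group $\Cr_n(k)$ is generated by involutions if and only if $n=2$.
\end{cor}

Theorem \ref{main} also applies to all finitely generated fields and to all non-archimedean local fields. It says nothing about algebraically closed or real closed fields.

\vspace{1em}

Here is the principle of the proof. Let $L/k$ be a Galois extension with group $G$. A birational modification of a $k$-variety changes its divisors over $L$ only by permutation $G$-modules. This observation underlies the obstructions to rationality of Manin \cite{Manin}, Swan \cite{Swan} and Voskresenskii \cite{Vos}, which retain the isomorphism classes of the modules involved. But these modules also have preferred bases, made of prime divisors. A birational self-map compares two such bases, and we take the determinant of the comparison. This is how Whitehead torsion is defined in topology \cite{Milnor}, and we borrow the name. When $G$ is cyclic of order $N$, the outcome is a homomorphism
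$$\tau:\Cr_n(k)\to\Z[\zeta_N]^*/(\text{roots of unity}),$$
constructed in Section \ref{sectorsion} without any resolution of singularities. The idea of obtaining homomorphisms from the divisors contracted by a map and by its inverse is due to Lin and Shinder \cite{LS1}, and is closely related to the work of Zakharevich \cite{Zak}. Their invariant records the birational types of these divisors, whereas $\tau$ records the linear equivalences between them.

The first value of $N$ for which the target of $\tau$ is non-trivial is $N=5$. It is then infinite cyclic, generated by the golden ratio. In Section \ref{secexample}, we realize this generator in dimension $3$, using a degenerate form of the classical quadro-cubic transformation of $\bP^4$.

\vspace{1em}

One may try to repair the failure of generation by allowing transformations that preserve a fibration. Blanc, Lamy and Zimmermann \cite[Theorem C]{BLZ} proved that linear and Jonqui\`eres transformations do not generate $\Cr_n(k)$ if $n\geq 3$ and $k\subset\bC$. For $n\geq 4$ and $k$ of characteristic $0$, Lin and Shinder \cite[\S 1.2]{LS2} showed that the transformations preserving arbitrary conic bundles or fibrations in rational surfaces do not suffice either. We obtain a statement of this last kind in dimension $3$, with no restriction on the characteristic.

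\begin{thm}[Theorem \ref{thkernel}]
\label{mainfib}
Let $k$ be as in Theorem \ref{main}. The kernel of $w_3$ contains $\PGL_4(k)$, $\Aut(\bA^3_k)$, all elements of finite order, and all transformations that preserve a fibration over a curve or a surface whose geometric generic fiber is integral and unirational. These elements therefore generate a subgroup of infinite index in $\Cr_3(k)$.
\end{thm}

Finally, a finite field has cyclic extensions of all degrees, hence one torsion $\tau_N$ for each $N\geq 2$. Let $\Cr_\infty(k)$ be the union of the groups $\Cr_n(k)$ along the inclusions $g\mapsto g\times\Id_{\bA^1}$. We determine the joint image of the torsions on this group.

\begin{thm}[Theorem \ref{thstable}]
\label{mainstable}
If $k$ is a finite field, there is a split surjection
$$(\tau_N)_{N\geq 2}:\Cr_\infty(k)\to\bigoplus_{N\geq 2}\Z[\zeta_N]^*/(\text{\textup{roots of unity}}).$$
\end{thm}

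\subsection*{Notation and conventions}

A \textit{variety} over a field $k$ is an integral separated $k$-scheme of finite type. A \textit{model} of an extension $K/k$ is a variety together with an identification of its function field with $K$. We write $\overline{k}$ for an algebraic closure of $k$.

Throughout, $L/k$ is a cyclic extension of degree $N\geq 2$, and $\sigma$ is a generator of $G:=\Gal(L/k)$. We set $\zeta=\zeta_N:=e^{2\pi i/N}$ and $F:=\Q(\zeta)$. We let $\mu=\{\pm\zeta^j\}$ be the group of roots of unity of $F$, and $\lambda\mapsto\overline{\lambda}$ be the complex conjugation.

We view $F$ as a $\Z[G]$-algebra via $\sigma\mapsto\zeta$ and set $M_F:=M\otimes_{\Z[G]}F$ for any $G$-module $M$. As $F$ is a direct factor of $\Q[G]$, the functor $M\mapsto M_F$ is exact. It kills torsion modules, and it kills $\Z[G/G']$ for every non-trivial subgroup $G'\subset G$.

If $U$ is a dense open subset of a regular geometrically integral variety $X$, we let $\Div(X,U)$ be the $G$-module of divisors on $X_L$ supported outside $U_L$.

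\section{Whitehead torsion}
\label{sectorsion}

In this section, we construct the torsion and explain how to compute it.

\subsection{Volumes}
\label{parvolumes}

If $W$ is a finite-dimensional $F$-vector space, we set
$$\Delta(W):=(\det W\setminus\{0\})/\mu$$
and call its elements \textit{volumes}. It is a torsor under $F^*/\mu$, and $\Delta(0)=F^*/\mu$. A short exact sequence $0\to W'\to W\to W''\to 0$ gives an isomorphism of torsors
\begin{equation}
\label{eqdet}
\Delta(W')\otimes\Delta(W'')\xrightarrow{\sim}\Delta(W).
\end{equation}
These isomorphisms are compatible with three-step filtrations and with $3\times 3$ diagrams of short exact sequences. There are no signs to keep track of, as $-1\in\mu$.

Let $I$ be a finite $G$-set. Picking one element in each free orbit yields a basis of $\Z[I]_F$. Other choices reorder this basis and multiply its vectors by powers of $\zeta$. Hence $\Z[I]_F$ carries a \textit{canonical volume}. The canonical volume attached to a disjoint union of $G$-sets is the product of the canonical volumes. We apply this to the modules $\Div(X,U)$, taking for $I$ the set of prime divisors of $X_L$ that do not meet $U_L$.

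\subsection{Charts}

We say that a finitely generated extension $K/k$ is \textit{admissible} if $K\otimes_k\overline{k}$ is a field that is unirational over $\overline{k}$. Its models are then geometrically integral and generically smooth, and $KL:=K\otimes_kL$ is a field. A subextension of an admissible extension is admissible.

\begin{Def}
A \textit{chart} of an admissible extension $K/k$ is a smooth affine model $U$ such that $\Pic(U_L)$ is a torsion group. We set
$$E(U):=\sO(U_L)^*/L^*\quad\text{and}\quad W(U):=E(U)_F.$$
\end{Def}

The group $E(U)$ is finitely generated, since it embeds in the group of divisors at infinity of a normal compactification of $U_L$. Thus $W(U)$ is finite-dimensional. A dense affine open subset of a chart is a chart, so that any two charts have a common open subset that is a chart.

\begin{lem}
\label{lemchart}
Let $X$ be a model of dimension $n$ of an admissible extension $K/k$.
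\begin{enumerate}[(i)]
\item There exist a finite extension $k'/L$ and a dominant generically finite rational map $\bP^n_{k'}\dashrightarrow X_L$ over $L$.
\item Some open subset of $X$ is a chart.
\end{enumerate}
\end{lem}

\begin{proof}
Restrict a unirational parametrization of $X_{\overline{k}}$ to a general linear subspace of dimension $n$. The resulting map is still dominant, and it is defined over a finite extension of $L$. This proves (i). It follows that there are a dense smooth affine open subset $U\subset X$, an open subset $V\subset\bA^n_{k'}$ and a finite flat surjective morphism $V\to U_L$. As $\Pic(V)=0$, taking norms shows that $\Pic(U_L)$ is killed by the degree of this morphism.
\end{proof}

If $U'\subset U$ are charts, the exact sequence
$$0\to E(U)\to E(U')\xrightarrow{\dv}\Div(U,U')\to\Pic(U_L)$$
gives rise to a short exact sequence
\begin{equation}
\label{eqshrink}
0\to W(U)\to W(U')\to\Div(U,U')_F\to 0.
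\end{equation}
Using the canonical volume of its last term, we get an isomorphism of torsors
\begin{equation}
\label{eqtransition}
\Delta(W(U))\xrightarrow{\sim}\Delta(W(U')).
\end{equation}
These isomorphisms are transitive. Indeed, if $U''\subset U'\subset U$, the set of prime divisors defining $\Div(U,U'')$ is the disjoint union of those defining $\Div(U,U')$ and $\Div(U',U'')$. Since the charts form a directed set, we may define
$$\Delta(K/k):=\varinjlim_U\Delta(W(U)).$$
This torsor under $F^*/\mu$ is identified with $\Delta(W(U))$ for every chart $U$.

\subsection{The torsion of an automorphism}

For use in Section \ref{secfib}, we allow automorphisms that move the constants. Let $\mathcal{A}(K/k)$ be the group of field automorphisms of $KL$ that commute with $G$ and map $L$ onto itself. Such an automorphism $\varphi$ preserves $K$ and $k$. The group $\mathcal{A}(K/k)$ contains $\Aut(K/k)$.

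Viewing a chart $U$ as the subalgebra $\sO(U)\subset K$, we see that $\varphi$ takes charts to charts. It transports units, prime divisors and orders of vanishing $G$-equivariantly. It therefore transports the sequences (\ref{eqshrink}), $F$-linearly and together with their canonical volumes. Consequently, $\varphi$ acts on $\Delta(K/k)$ as an automorphism of torsors.

\begin{Def}
The \textit{Whitehead torsion} of $\varphi\in\mathcal{A}(K/k)$ is the unique element $\tau_{K/k}(\varphi)\in F^*/\mu$ such that
$$\varphi(\delta)=\tau_{K/k}(\varphi)\cdot\delta\quad\text{for all }\delta\in\Delta(K/k).$$
If $g$ is a birational self-map over $k$ of a model of $K/k$, we set $\tau(g):=\tau_{K/k}(g^*)$.
\end{Def}

By construction, $\tau_{K/k}$ is a homomorphism, and so is $\tau$ because its target is abelian. Since $F^*/\mu$ is torsion-free, $\tau$ is trivial on elements of finite order. If $g$ is an automorphism of a chart $U$, then
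\begin{equation}
\label{eqauto}
\tau(g)=\det\big(g^*\,|\,W(U)\big).
\end{equation}

\begin{prop}
\label{propunit}
Let $g\in\Cr_n(k)$.
\begin{enumerate}[(i)]
\item The torsion $\tau(g)$ belongs to $\Z[\zeta]^*/\mu$.
\item One has $\tau(g\times\Id_{\bA^1})=\tau(g)$.
\end{enumerate}
\end{prop}

\begin{proof}
The affine space $\bA^n_k$ is a chart with $W(\bA^n_k)=0$. Let $\delta_0$ be the element of $\Delta(k(\bA^n)/k)$ given by $1\in\Delta(0)$. If $U\subset\bA^n_k$ is a dense affine open subset, the map $\dv:E(U)\to\Div(\bA^n_k,U)$ is an isomorphism. The image $\Lambda(U)$ of $E(U)$ in $W(U)$ is thus a free $\Z[\zeta]$-module, and $\delta_0$ is represented in $\Delta(W(U))$ by the exterior product of a basis of $\Lambda(U)$.

Choose dense affine open subsets $U,U'\subset\bA^n_k$ such that $g$ induces an isomorphism $U\xrightarrow{\sim}U'$. Then $\tau(g)$ is the determinant, in bases as above, of the isomorphism $g^*:\Lambda(U')\to\Lambda(U)$ of free $\Z[\zeta]$-modules. This proves (i).

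If $U$ is a chart of $K/k$, then $U\times\bA^1$ is a chart of $K(t)/k$ with the same units. Taking the product with $\bA^1$ does not change the sequences (\ref{eqshrink}) or their canonical volumes. We get an $\Aut(K/k)$-equivariant isomorphism $\Delta(K/k)\simeq\Delta(K(t)/k)$, which proves (ii).
\end{proof}

\subsection{Projective models}
\label{parproj}

Let $X$ be a regular projective model of an admissible extension $K/k$, and set $P(X):=\Pic(X_L)_F$. For any chart $U\subset X$, there is an exact sequence
\begin{equation}
\label{eqproj}
0\to W(U)\xrightarrow{\dv}\Div(X,U)_F\to P(X)\to 0.
\end{equation}
Given $\delta\in\Delta(K/k)=\Delta(W(U))$, let $\delta^X\in\Delta(P(X))$ be the volume whose product with $\delta$ under (\ref{eqdet}) is the canonical volume of $\Div(X,U)_F$. It does not depend on $U$: passing to a smaller chart $U'$ multiplies the volumes on the first two terms of (\ref{eqproj}) by the canonical volume of $\Div(U,U')_F$. Clearly,
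\begin{equation}
\label{eqdual}
(\lambda\delta)^X=\lambda^{-1}\delta^X\quad\text{for }\lambda\in F^*/\mu.
\end{equation}

If $P(X)=0$, we let $\delta_X\in\Delta(K/k)$ be the unique element such that $(\delta_X)^X=1$. In other words, for every chart $U\subset X$, it is the inverse image of the canonical volume by the isomorphism $\dv:W(U)\to\Div(X,U)_F$.

\begin{ex}
\label{exaffine}
Suppose that $X$ contains an open subset $U\simeq\bA^n_k$ whose complement is a geometrically irreducible divisor. All the terms of (\ref{eqproj}) then vanish. Hence $P(X)=0$, and $\delta_X$ is the element $1\in\Delta(W(U))=\Delta(0)$.

This applies to $X=\bP^n_k$. Since $\delta_{\bP^n}$ is preserved by $\PGL_{n+1}(k)$, the torsion is trivial on this group. By (\ref{eqauto}), it is also trivial on $\Aut(\bA^n_k)$.
\end{ex}

\section{Counterexamples to generation by involutions}
\label{secexample}

We now assume that $N=5$ and prove Theorem \ref{main}. Recall that $\Z[\zeta_5]^*/\mu$ is an infinite cyclic group, generated by the class of
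\begin{equation}
\label{eqgolden}
1+\zeta=-\zeta^3\cdot\frac{1+\sqrt{5}}{2}.
\end{equation}

\subsection{A monomial transformation}

Let $\bP\simeq\bP^4_k$ be the projective space of lines in the $k$-vector space $L$. For $i\in\Z/5\Z$, let $x_i$ be the $L$-linear form on $L\otimes_kL$ given by $a\otimes b\mapsto\sigma^i(a)b$. The $x_i$ are homogeneous coordinates on $\bP_L$, on which the Galois group acts by $\sigma(x_i)=x_{i+1}$. The open subset $\{x_0x_1x_2x_3x_4\neq 0\}$ descends to an affine open subset $T\subset\bP$.

The polynomial maps $a\mapsto a\,\sigma(a)$ and $a\mapsto a\,\sigma^2(a)\,\sigma^4(a)$ of the $k$-vector space $L$ induce $k$-morphisms $m,m':T\to T$. Over $L$, they are given by
\begin{equation}
\label{eqm}
m:(x_i)_i\mapsto(x_ix_{i+1})_i\quad\text{and}\quad m':(x_i)_i\mapsto(x_ix_{i+2}x_{i+4})_i.
\end{equation}
Both $m\circ m'$ and $m'\circ m$ multiply all the coordinates by $x_0x_1x_2x_3x_4$. Hence $m$ and $m'$ are inverse automorphisms of $T$.

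\subsection{A quadric and a hyperplane}

Let $H\subset\bP$ and $Q\subset\bP$ be defined over $k$ by the equations $\Tr_{L/k}(a)=0$ and $\Tr_{L/k}(a\,\sigma(a))=0$. Thus
\begin{align*}
H_L&=\{x_0+x_1+x_2+x_3+x_4=0\},\\
Q_L&=\{x_0x_1+x_1x_2+x_2x_3+x_3x_4+x_4x_0=0\}.
\end{align*}
Set $H^\circ:=H\cap T$ and $Q^\circ:=Q\cap T$. By (\ref{eqm}), the map $m$ restricts to an isomorphism $Q^\circ\xrightarrow{\sim}H^\circ$.

\begin{lem}
\label{lemquadric}
The quadric $Q$ is smooth and has a $k$-point. The five hyperplane sections $Q_L\cap\{x_i=0\}$ are distinct smooth quadric surfaces.
\end{lem}

\begin{proof}
At a singular point of $Q_{\overline{k}}$, one has $x_{i+2}=-x_i$ for all $i$. Iterating five times gives $2x_i=0$, which is impossible if the characteristic is not $2$. In characteristic $2$, all the $x_i$ would be equal, but $(1:1:1:1:1)$ does not lie on $Q_{\overline{k}}$.

A non-zero element of $L$ of trace $0$ defines a $k$-point of $H^\circ$, since none of its conjugates vanishes. Its image by $m'$ is a $k$-point of $Q$.

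The section by $\{x_0=0\}$ has equation $x_2(x_1+x_3)+x_3x_4=0$, hence is a smooth quadric surface. The other sections are its conjugates. They are distinct because each of them spans its hyperplane.
\end{proof}

We compare the two evident ways of seeing that $Q$ is rational: the projection from a point, and the map $m$.

\begin{lem}
\label{lemproj}
One has $P(Q)=0$. If $\pi:Q\dashrightarrow\bP^3_k$ is the projection from a $k$-point of $Q$, then $\pi^*\delta_{\bP^3}=\delta_Q$.
\end{lem}

\begin{proof}
After splitting off a hyperbolic plane, we may choose coordinates over $k$ in which
$$Q=\{z_0z_4+c(z_1,z_2,z_3)=0\}\quad\text{and}\quad\pi(z)=(z_0:z_1:z_2:z_3).$$
The conic $\{c=0\}$ is smooth because $Q$ is. The map $\pi$ identifies the open subset $\{z_0\neq 0\}$ of $Q$ with $\bA^3_k\subset\bP^3_k$. The complement of this open subset is a cone over the conic, hence is geometrically irreducible. It remains to apply Example \ref{exaffine} to both $Q$ and $\bP^3_k$.
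\end{proof}

\begin{lem}
\label{lemm}
One has $m^*\delta_H=(1+\zeta)\,\delta_Q$.
\end{lem}

\begin{proof}
The groups $\Pic(H_L)$ and $\Pic(Q_L)$ are generated by the hyperplane class, so that $H^\circ$ and $Q^\circ$ are charts. Let $D\subset H_L$ and $D'\subset Q_L$ be the prime divisors $\{x_0=0\}$. The $G$-module $\Div(H,H^\circ)$ is free of rank $1$ with basis $D$. By Lemma \ref{lemquadric}, the $G$-module $\Div(Q,Q^\circ)$ is free of rank $1$ with basis $D'$. It follows that $W(H^\circ)$ and $W(Q^\circ)$ are one-dimensional.

On $H_L$, the divisor of $x_0/x_1$ is $(1-\sigma)D$. On $Q_L$, the divisor of $x_0/x_2$ is $(1-\sigma^2)D'$. Writing $[u]$ for the class of a unit $u$ in these vector spaces, we find
$$\delta_H=\frac{1}{1-\zeta}\,[x_0/x_1]\quad\text{and}\quad\delta_Q=\frac{1}{1-\zeta^2}\,[x_0/x_2].$$
Since $m^*(x_0/x_1)=(x_0x_1)/(x_1x_2)=x_0/x_2$, we conclude that
\[m^*\delta_H=\frac{1-\zeta^2}{1-\zeta}\,\delta_Q=(1+\zeta)\,\delta_Q.\qedhere\]
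\end{proof}

\subsection{A cubic transformation of space}

Fix a $k$-isomorphism $\iota:\bP^3_k\xrightarrow{\sim}H$ and a projection $\pi$ as in Lemma \ref{lemproj}.

\begin{thm}
\label{thcubic}
The transformation $f:=\pi\circ m'\circ\iota\in\Cr_3(k)$ is given by cubic forms and satisfies $\tau(f)=(1+\zeta)^{-1}$.
\end{thm}

\begin{proof}
The maps $\iota$ and $\pi$ are linear, and $m'$ is given by cubic forms. As $m'$ is the inverse of $m$, Lemmas \ref{lemproj} and \ref{lemm} give
\[f^*\delta_{\bP^3}=\iota^*(m')^*\delta_Q=(1+\zeta)^{-1}\iota^*\delta_H=(1+\zeta)^{-1}\delta_{\bP^3}.\qedhere\]
\end{proof}

\begin{cor}
\label{corZ}
For $n\geq 3$, the formula $\tau(g)=(1+\zeta)^{-w_n(g)}$ defines a homomorphism $w_n:\Cr_n(k)\to\Z$ such that $w_n(f\times\Id_{\bA^{n-3}})=1$. In particular, $f\times\Id_{\bA^{n-3}}$ is not a product of elements of finite order.
\end{cor}

\begin{proof}
The homomorphism $w_n$ is well defined by Proposition \ref{propunit} (i) and (\ref{eqgolden}). Its value on $f\times\Id_{\bA^{n-3}}$ is given by Theorem \ref{thcubic} and Proposition \ref{propunit} (ii). It vanishes on elements of finite order, as $\Z$ is torsion-free.
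\end{proof}

\begin{rem}
The quadrics $x_ix_{i+1}$ cut out a cycle of five lines in $\bP_L$. Thus $m$ is a degeneration of the quadro-cubic transformation attached to a smooth quintic curve of genus $1$. Such curves are the source of the three-dimensional examples of Lin and Shinder \cite[\S 3.3]{LS1}.

Their invariant vanishes on $f$ if $k$ is finite. Indeed, the divisors $Q\setminus Q^\circ$ and $H\setminus H^\circ$ are birational $k$-varieties, both with function field $L(s,t)$. The cone and the plane removed in the proof of Lemma \ref{lemproj} are also birational, because the conic has a $k$-point.
\end{rem}

\begin{rem}
By (\ref{eqauto}), the automorphism $m$ of the open subset $T\subset\bP^4_k$ has torsion $1+\zeta$. So $\tau$, unlike the invariant of \cite{LS1}, can be non-trivial on transformations that are regularizable in the sense of \cite[Definition 4.1]{LS1}. We do not decide whether such transformations generate $\Cr_3(k)$ when $k$ is finite.
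\end{rem}

\section{Transformations preserving a fibration}
\label{secfib}

We return to an arbitrary $N\geq 2$. We show that the torsion is multiplicative in fibrations, and that the intersection form constrains it in dimension at most $2$.

\subsection{A product formula}

Let $K/k$ be an admissible extension, and let $K_0$ be an intermediate field such that $K/K_0$ is admissible. We define $\Delta(K/K_0)$ and $\tau_{K/K_0}$ by means of the cyclic extension $K_0L/K_0$.

\begin{prop}
\label{propproduct}
If $\varphi\in\Aut(K/k)$ satisfies $\varphi(K_0)=K_0$, then
$$\tau_{K/k}(\varphi)=\tau_{K_0/k}(\varphi|_{K_0})\cdot\tau_{K/K_0}(\varphi).$$
\end{prop}

\begin{proof}
Let us call a morphism $p:U\to U_0$ from a chart of $K/k$ to a chart of $K_0/k$ \textit{good} if it induces the inclusion $K_0\subset K$ and is smooth and surjective with geometrically integral fibers. As the models of $K/K_0$ are geometrically integral, spreading out shows that any two given charts of $K/k$ and $K_0/k$ may be shrunk so as to yield a good morphism. In particular, good morphisms exist, and any two of them restrict to a common one.

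Let $p:U\to U_0$ be good. Its generic fiber $U_\eta$ is a chart of $K/K_0$. The prime divisors of $U_L$ that do not dominate $(U_0)_L$ are exactly the pull-backs of the prime divisors of $(U_0)_L$. We claim that the sequence
\begin{equation}
\label{eqfib}
0\to W(U_0)\to W(U)\to W(U_\eta)\to 0
\end{equation}
is exact. An element of $(K_0L)^*$ that is invertible on $U_L$ is invertible on $(U_0)_L$, so that $0\to E(U_0)\to E(U)\to E(U_\eta)$ is exact. If $u$ is an invertible function on $U_\eta\otimes_kL$, its divisor on $U_L$ is of the form $p^*D$. There are $r\geq 1$ and $v\in(K_0L)^*$ such that $rD=\dv(v)$, and then $u^r/v$ is invertible on $U_L$. The cokernel of $E(U)\to E(U_\eta)$ is therefore torsion, and the claim follows.

From (\ref{eqfib}), we get an isomorphism
\begin{equation}
\label{eqproduct}
\Delta(K_0/k)\otimes\Delta(K/K_0)\xrightarrow{\sim}\Delta(K/k).
\end{equation}
Let us check that it does not depend on $p$. If $U'\to U_0'$ is a good restriction of $p$, the sequence (\ref{eqfib}) injects into its analogue for $U'\to U_0'$. By (\ref{eqshrink}), the quotient is
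\begin{equation}
\label{eqquotient}
0\to\Div(U_0,U_0')_F\xrightarrow{p^*}\Div(U,U')_F\to\Div(U_\eta,U'_\eta)_F\to 0.
\end{equation}
As $U'\to U_0'$ is surjective, a prime divisor of $(U_0)_L$ meets $(U_0')_L$ if and only if its pull-back meets $U'_L$. So (\ref{eqquotient}) comes from the partition of the prime divisors of $U_L$ lying outside $U'_L$ into vertical and horizontal ones. It is thus compatible with the canonical volumes, which proves the independence.

Since $\varphi$ takes good morphisms to good morphisms, the isomorphism (\ref{eqproduct}) is $\varphi$-equivariant. This is the desired formula.
\end{proof}

\subsection{Curves and surfaces}

The product $\lambda\overline{\lambda}\in F^*$ only depends on the class of $\lambda$ in $F^*/\mu$, so that the next statement makes sense.

\begin{prop}
\label{propsurface}
Let $K/k$ be an admissible extension of transcendence degree $1$ or $2$. For all $\varphi\in\mathcal{A}(K/k)$, the torsion $\lambda:=\tau_{K/k}(\varphi)$ satisfies $\lambda\overline{\lambda}\in\Q^*$.
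\end{prop}

\begin{proof}
In transcendence degree $1$, let $C$ be the regular projective model of $K/k$. By Lemma \ref{lemchart} (i) and a norm argument, the divisor classes of degree $0$ on $C_L$ are torsion. Hence $P(C)=0$. As $C$ is unique, $\varphi$ fixes $\delta_C$, and $\lambda=1$.

In transcendence degree $2$, we use two facts that hold over any field. Regular projective models exist \cite{Lipman}. Moreover, rational maps from such a model to a projective variety are resolved by blowing up closed points, and any two such models are dominated by a third one through sequences of blow-ups of closed points \cite[\S\S 54.4 and 54.17]{Stacks}.

Let $S$ be a regular projective model. We first note that the intersection form on $\Pic(S_L)\otimes\Q$ is non-degenerate. Indeed, Lemma \ref{lemchart} (i) provides a generically finite surjective morphism $\rho:\Sigma\to S_L$, where $\Sigma$ is obtained from $\bP^2_{k'}$ by blowing up closed points. If $D\in\Pic(S_L)$ is numerically trivial, then so is $\rho^*D$. Hence $\rho^*D=0$, and $\deg(\rho)D=\rho_*\rho^*D=0$.

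As the intersection form is $G$-invariant, the formula
$$h(D\otimes 1,D'\otimes 1):=\sum_{j\in\Z/N\Z}(D\cdot\sigma^jD')\,\zeta^j$$
defines a Hermitian form $h$ on $P(S)$. This form is non-degenerate. To see it, identify $P(S)$ with the isotypic component of $\Pic(S_L)\otimes\Q$ on which $\Q[G]$ acts through $F$. This component is an orthogonal direct summand, and $\Tr_{F/\Q}\circ h$ is $N$ times its intersection form.

For $\delta\in\Delta(K/k)$, let $d_S(\delta)\in F^*/\Q^*$ be the class of the Gram determinant of $h$ in a basis of $P(S)$ representing the volume $\delta^S$ of \S\ref{parproj}. (If $P(S)=0$, the Gram determinant of $\alpha\in\Delta(0)$ is understood to be $\alpha\overline{\alpha}$.) By (\ref{eqdual}),
\begin{equation}
\label{eqdisc}
d_S(\lambda\delta)=(\lambda\overline{\lambda})^{-1}d_S(\delta).
\end{equation}

We claim that $d_S$ does not depend on $S$. It suffices to compare $S$ with its blow-up $S'$ at a closed point $x$. Choose a chart $U\subset S\setminus\{x\}$, and let $I$ be the set of exceptional curves of $S'_L\to S_L$. These curves are disjoint and are permuted transitively by $G$. Pulling back yields decompositions
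$$\Div(S',U)=\Div(S,U)\oplus\Z[I]\quad\text{and}\quad\Pic(S'_L)=\Pic(S_L)\oplus\Z[I].$$
The first one respects the canonical volumes, because total and strict transforms differ by elements of $\Z[I]$. It follows that $\delta^{S'}$ is the product of $\delta^S$ and of the canonical volume of $\Z[I]_F$. The second decomposition is orthogonal. If $G$ does not act freely on $I$, then $\Z[I]_F=0$ and the Gram determinant is unchanged. Otherwise, it is multiplied by $h(e,e)=(e\cdot e)$ for some $e\in I$, which is a non-zero integer. This proves the claim.

Finally, $\varphi$ transports $S$ to another regular projective model, compatibly with the action of $G$ and with intersection numbers. The claim thus implies that $d_S(\varphi(\delta))=d_S(\delta)$, and (\ref{eqdisc}) shows that $\lambda\overline{\lambda}\in\Q^*$.
\end{proof}

\subsection{The kernel of the torsion}

\begin{thm}
\label{thkernel}
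Let $g\in\Cr_n(k)$. Suppose that there are subfields
$$k=K_0\subset K_1\subset\dots\subset K_r=k(\bP^n)$$
such that $g^*K_i=K_i$ and $K_i/K_{i-1}$ is admissible of transcendence degree $1$ or $2$, for all $1\leq i\leq r$. Then $\tau(g)=1$.
\end{thm}

\begin{proof}
The extensions $K_i/k$ are admissible, as subextensions of $k(\bP^n)/k$. By Proposition \ref{propproduct}, the torsion $\tau(g)$ is the product of the $\tau_{K_i/K_{i-1}}(g^*|_{K_i})$. By Proposition \ref{propunit} (i), it is represented by a unit $u\in\Z[\zeta]^*$. Proposition \ref{propsurface}, applied over each of the fields $K_{i-1}$, shows that $u\overline{u}\in\Q^*$. Being a positive rational number and a unit, $u\overline{u}$ equals $1$. Since $\Gal(F/\Q)$ is abelian, all the conjugates of $u$ have absolute value $1$. By Kronecker's theorem, $u\in\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainfib}]
The groups $\PGL_4(k)$ and $\Aut(\bA^3_k)$ are dealt with in Example \ref{exaffine}, and the elements of finite order in Corollary \ref{corZ}. To say that $g\in\Cr_3(k)$ preserves a dominant rational map $\bP^3_k\dashrightarrow B$ means that $g^*k(B)=k(B)$. The hypothesis on the geometric generic fiber means that $k(\bP^3)/k(B)$ is admissible. Theorem \ref{thkernel} then applies to $k\subset k(B)\subset k(\bP^3)$. The last assertion holds because $w_3$ is surjective.
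\end{proof}

\begin{rem}
Taking $r=1$ in Theorem \ref{thkernel} shows that $\tau$ is trivial on $\Cr_2(k)$, for all $k$ and all $N$. The dimension in Theorem \ref{thcubic} is thus the smallest possible.
\end{rem}

\section{The stable Cremona group of a finite field}

In this last section, $k=\bF_q$. For $N\geq 2$, we denote by $\tau_N$ the torsion associated with the extension $\bF_{q^N}/\bF_q$ and its Frobenius generator, and by $\mathcal{U}_N$ the quotient of $\Z[\zeta_N]^*$ by its roots of unity. By Proposition \ref{propunit}, we get homomorphisms $\tau_N:\Cr_\infty(k)\to\mathcal{U}_N$.

\begin{lem}
\label{lemsupport}
If $g\in\Cr_n(k)$, then $\tau_N(g)=1$ for all but finitely many $N$.
\end{lem}

\begin{proof}
Let $U,U'\subset\bA^n_k$ be as in the proof of Proposition \ref{propunit}. Suppose that $N$ exceeds the number of geometric irreducible components of the complement of $U$, and also that of the complement of $U'$. Then $\Gal(\bF_{q^N}/\bF_q)$ has no free orbit on the components over $\bF_{q^N}$ of either complement. Hence $\Lambda(U)=\Lambda(U')=0$, and $\tau_N(g)=1$.
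\end{proof}

Let $T_N$ be the $k$-torus whose character group is $\Z[\zeta_N]$, with the Frobenius acting as multiplication by $\zeta_N$. We use the following theorem of Voskresenskii \cite[\S 5.1]{Vos}: for every $N$, there exists $r\geq 0$ such that $T_N\times\bA^r_k$ is $k$-rational.

\begin{thm}
\label{thstable}
The homomorphism $(\tau_N)_{N\geq 2}:\Cr_\infty(k)\to\bigoplus_{N\geq 2}\mathcal{U}_N$ is surjective and admits a homomorphic section.
\end{thm}

\begin{proof}
It takes values in the direct sum by Lemma \ref{lemsupport}. Fix $N\geq 2$, and choose $r$ such that $V_N:=T_N\times\bA^r_k$ is $k$-rational. A unit $u\in\Z[\zeta_N]^*$ defines an automorphism of $T_N$ that acts on characters as multiplication by $u$. Let $g_u$ be its product with the identity of $\bA^r_k$.

Let us compute $\tau_M(g_u)$ for $M\geq 2$. The Picard group of $V_N$ over any finite extension of $k$ is torsion, because it vanishes over a splitting field of $T_N$. So $V_N$ is a chart with respect to $L=\bF_{q^M}$. Over a splitting field, the invertible functions on $V_N$ are the products of a constant and a character. It follows that $E(V_N)$ is the group of characters of $T_N$ defined over $L$. This group is $\Z[\zeta_N]$ if $N$ divides $M$, and is zero otherwise. Consequently, $W(V_N)=0$ if $M\neq N$, and $W(V_N)=\Q(\zeta_N)$ if $M=N$. By (\ref{eqauto}),
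\begin{equation}
\label{eqtori}
\tau_N(g_u)=u\quad\text{and}\quad\tau_M(g_u)=1\ \text{ for }M\neq N.
\end{equation}

The group $\mathcal{U}_N$ is free abelian, so we may lift it to a subgroup of $\Z[\zeta_N]^*$. Through a birational map between $V_N$ and an affine space, $u\mapsto g_u$ then gives a birational action of $\mathcal{U}_N$ on finitely many variables. Use disjoint sets of variables for distinct values of $N$. These actions commute, and they define a homomorphism $\bigoplus_N\mathcal{U}_N\to\Cr_\infty(k)$. The torsions are invariant under conjugation and under the addition of variables, so (\ref{eqtori}) shows that this homomorphism is a section.
\end{proof}

\end{document}
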